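\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Classification of large solutions]{Classification of large solutions for the prescribed scalar curvature equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation
\[
-\Delta u=K(y)u^{2^*-1},\quad u>0\ \text{ in }\R^N,\quad u\in D^{1,2}(\R^N),\qquad N\ge5,
\]
where $K$ is invariant under the rotations of one plane and has a circle of maximum points of flatness order $m\in[2,N-2)$. Wei and Yan constructed solutions with bubbles at the vertices of a regular polygon. If $m>\frac{N-2}2$ and $\Delta K>0$ at the other critical points, we prove that, up to rotation, these are the only solutions outside a compact set. No energy bound and no ansatz are assumed. The conclusion fails whenever $m<\frac{N-2}2$.
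\end{abstract}

\maketitle

\section{Introduction}

In stereographic coordinates, the problem of finding a conformal metric on $\mathbb S^N$ with given scalar curvature reads
\begin{equation}\label{eq}
-\Delta u=K(y)u^{2^*-1},\quad u>0\ \text{ in }\R^N,\quad u\in D^{1,2}(\R^N),\qquad 2^*=\tfrac{2N}{N-2}.
\end{equation}
There is a well developed blow-up theory for \eqref{eq} when $N\le 4$, and when the critical points of $K$ are isolated or flat enough; see \cite{CL1,CL2,L,SZ}. Much less is known when $N\ge5$ and $K$ has a continuum of maximum points.

By \cite{CGS}, the positive solutions of $-\Delta u=u^{2^*-1}$ in $\R^N$ are
\[
U_{x,\ep}(y)=\ep^{-\frac{N-2}2}U\Bigl(\frac{y-x}\ep\Bigr),\qquad U(y)=c_N(1+|y|^2)^{-\frac{N-2}2},\quad c_N=(N(N-2))^{\frac{N-2}4}.
\]
Write $y=(y',y'')\in\R^2\times\R^{N-2}$, let $R_\theta$ be the rotation of $y'$ by the angle $\theta$, and put
\[
z(y)=(|y'|-1,y'')\in\R^{N-1},\qquad \Gamma=\{y:\ z(y)=0\}.
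\]
Wei and Yan \cite{WY} proved the following.

\medskip
{\bf Theorem A.} {\it Let $N\ge5$. Let $K$ be positive and radial, with $K(r)=1-c_0|r-1|^m+O(|r-1|^{m+\theta})$ near $r=1$, where $c_0,\theta>0$ and $2\le m<N-2$. Then for each large $k$, \eqref{eq} has a solution close to a sum of $k$ equal bubbles, centered at the vertices of a regular $k$-gon near $\Gamma$.}
\medskip

For $m=2$, Guo, Musso, Peng and Yan \cite{GMPY} showed that these solutions are non-degenerate in the class of functions with the symmetry of the polygon, and used this to attach a second ring of bubbles. They also observed that the method of Deng, Lin and Yan \cite{DLY} gives uniqueness among solutions of the form in Theorem~A. Related constructions are in \cite{DMW,LWY,PWW}. For $m=N-2$ there may be only finitely many solutions \cite{JP}.

The existence and uniqueness results just mentioned start from an ansatz. The question studied here is the converse one: \emph{must a large solution be one of these polygons?} An arbitrary solution could have any number of bubbles, with unrelated heights and distances, arranged in clusters or towers.

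Throughout, $N\ge5$ and $2\le m<N-2$, and we assume:

\smallskip
(K1) $K=K(|y'|,y'')$ comes from a positive $C^2$ function on $\mathbb S^N$.

(K2) As $z\to0$, $K=1-Q(z)+o(|z|^m)$ and $\nabla_zK=-\nabla Q(z)+o(|z|^{m-1})$, where $Q\in C^1(\R^{N-1})$ is even, convex and homogeneous of degree $m$.
\smallskip

All results hold in each of the following two settings.
\begin{itemize}
\item[(I)] $Q(z)>0$ for $z\ne0$. \emph{No symmetry is imposed on solutions.} We put $E=\R^{N-1}$.
\item[(II)] $K$ is radial in $y''$ and $Q(1,0)>0$. Solutions are required to be radial in $y''$, but have no symmetry in $y'$. We put $E=\R\times\{0\}$.
\end{itemize}
Setting (II) includes radial $K$. Such a $K$ has a whole sphere of maxima, and the solutions of \cite{DMW,GMPY} show that some restriction on $u$ is then needed.

The polygonal solutions exist in both settings (Proposition~\ref{p:ex}). For each large $k$ there is a solution $u_k$, invariant under $R_{2\pi/k}$ and even in $y_2$, such that
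\begin{equation}\label{uk}
u_k=(1+o(1))\sum_{j=1}^kU_{R_{2\pi j/k}x^k,\,\ep_k},\qquad z(x^k)=o(\ep_k),\qquad \ep_k\sim k^{-\frac{N-2}{N-2-m}},
\end{equation}
uniformly in $\R^N$. To describe all large solutions we need a condition away from $\Gamma$.

\smallskip
(K3) $\Delta K>0$ at every critical point of $K$ in $\mathbb S^N\setminus\Gamma$. In setting (II), this is required only in $\{y''=0\}\cup\{\infty\}$.
\smallskip

Our main result is the following classification.

\begin{theorem}\label{th1}
Assume {\rm(K1)--(K3)} and $m>\frac{N-2}2$. There is $C_0$ such that every solution of \eqref{eq} with $\sup u/U>C_0$ equals $u_k\circ R_\theta$ for some $k$ and $\theta$.
\end{theorem}

The solutions with $u/U\le C_0$ form a compact subset of $C^2(\mathbb S^N)$. Thus the solution set consists of a compact set and exactly one circle of solutions for each large $k$. In particular, every solution of large energy has a dihedral symmetry. Examples on $\mathbb S^N=\{|w|=1\}$ are $K=1-\frac12(w_3^2+\dots+w_{N+1}^2)^{m/2}$ in setting (I) and $K=1-\frac12|w_{N+1}|^m$ in setting (II). For $N=5$ the whole range of $m$ in Theorem~A is covered, including $m=2$.

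There is also a local version. It does not need (K3) and includes the borderline exponent, for instance $N=6$, $m=2$.

\begin{theorem}\label{th2}
Assume {\rm(K1)}, {\rm(K2)} and $m\ge\frac{N-2}2$. Let $v_n$ be solutions such that $\max v_n\to\infty$ and $v_n/U$ is bounded outside each neighborhood of $\Gamma$. If $m=\frac{N-2}2$, assume also that $v_n\to0$ in $\R^N\setminus\Gamma$. Then $v_n=u_{k_n}\circ R_{\theta_n}$ for all large $n$.
\end{theorem}

The threshold $\frac{N-2}2$ is sharp.

\begin{theorem}\label{th3}
Assume {\rm(K1)}, {\rm(K2)} and $m<\frac{N-2}2$. There are $0<c_1<c_2<1$ such that, for each large even $k$, \eqref{eq} has a solution $(1+o(1))\sum_{j=1}^kU_{x_j,\ep_j}$, where $x_j$ has angle $2\pi j/k$, $z(x_j)=O(\ep_j)$, and
\[
\ep_{j+2}=\ep_j\sim k^{-\frac{N-2}{N-2-m}},\qquad c_1\le\ep_1/\ep_2\le c_2 .
\]
These solutions tend to zero off $\Gamma$ and are not rotations of the solutions \eqref{uk}.
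\end{theorem}

The proof of the classification has three parts. We first show that any large solution is pointwise a sum of bubbles, with a relative error that is small independently of their number. Here we use the point selection and Pohozaev arguments of \cite{L,SZ} and the radius of influence of a bubble from \cite{D,DHR}. The role of the exponent $\frac{N-2}2$ at isolated critical points was found by Chen and Lin \cite{CL1,CL2}.

After rescaling, the bubbles become unknown charges at unknown points of a line. The main step is a Liouville theorem saying that the charges are equal and equally spaced. Equilibria of \emph{identical} particles on a line were studied in \cite{F,GK}. Here the charges are free, and Theorem~\ref{th3} shows that rigidity can then fail. A conserved Pohozaev flux carries the local conclusion around the circle.

Finally we prove uniqueness with local Pohozaev identities, as in \cite{DLY,GMPY}. Since no periodicity is assumed, the linearized problem has almost neutral long waves. We deal with them by using the gaps as unknowns and the flux as an equation.

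The three parts occupy sections~2, 3 and~4. The theorems are proved in section~5, and the appendix contains an estimate for the Green's function.

\section{The blow-up analysis}

We use the notation
\[
s=N-2,\quad \nu=\frac s2,\quad p=2^*-1,\quad \gamma=\frac m\nu-1,\quad \zeta=\sum_{j\ge1}j^{-s},\quad b=s|\mathbb S^{N-1}|.
\]
Thus $\frac4s-1\le\gamma<1$, and $\gamma\ge0$ means $m\ge\frac{N-2}2$. Let $G=b^{-1}|y|^{-s}$, $\|V\|_\cK=\sup G*|V|$ and $X=(-y_2,y_1,0)$. A solution of \eqref{eq} is $C^2$ on the sphere and satisfies $u=G*(Ku^p)$. By the maximum principle,
\begin{equation}\label{sh}
u\ge a\ \text{ in }B_\rho(x)\quad\Longrightarrow\quad u(y)\ge a\rho^s|y-x|^{-s}\ \text{ for }|y-x|\ge\rho .
\end{equation}

The local Pohozaev identities below follow by direct differentiation, using $X\cdot\nabla K=0$.

\begin{lemma}\label{l:poh}
Let $-\Delta u=Ku^p+f$ and $\TT=\nabla u\otimes\nabla u-\bigl(\frac12|\nabla u|^2-\frac1{2^*}Ku^{2^*}\bigr)\mathrm{Id}$. For $e,x\in\R^N$,
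\begin{align}
\dv(\TT e)&=\tfrac1{2^*}u^{2^*}\partial_eK-f\partial_eu,\qquad\qquad \dv(\TT X)=-f\,X\cdot\nabla u,\label{P1}\\
\dv\bigl(\TT(y-x)+\nu u\nabla u\bigr)&=\tfrac1{2^*}u^{2^*}(y-x)\cdot\nabla K-f\bigl((y-x)\cdot\nabla u+\nu u\bigr).\label{P2}
\end{align}
If $K$ is replaced by $0$ and $u=q|y-x|^{-s}+h$ with $h$ harmonic in $\overline{B_\rho(x)}$, then the fluxes of $\TT e$ and $\TT(y-x)+\nu u\nabla u$ out of $B_\rho(x)$ are $-bq\,\partial_eh(x)$ and $-b\nu q\,h(x)$.
\end{lemma}

For $\xi\in\R^{N-1}$ and $t>0$ define
\[
M(\xi,t)=\int_{\R^N}Q\bigl(\xi+t(Y_1,Y'')\bigr)U^{2^*}(Y)\,dY,\qquad M_0=M(0,1),\qquad \kappa=\frac{mM_0}{Nbc_N^2}>0 .
\]
As a convolution, $M$ is smooth. It is even in $\xi$, and $M(0,t)=M_0t^m$. For $e\in E\setminus\{0\}$, $\partial_e^2Q$ is a nonzero nonnegative measure. Hence
\begin{equation}\label{M}
\nabla_\xi M(0,t)=0,\qquad \nabla^2_\xi M>0\ \text{ on }E,\qquad \xi\cdot\nabla_\xi M>0\ \text{ for }\xi\in E\setminus\{0\}.
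\end{equation}

In the rest of this section, $\gamma\ge0$ and $u=v_n$ is a sequence of solutions with $\sup u/U\to\infty$. We omit the index $n$ and pass to subsequences freely. A blow-up point is a point of $\mathbb S^N$ near which $u/U$ is unbounded. We assume that
\begin{equation}\label{star}
\nabla K\ne0\ \text{ or }\ \Delta K>0\quad\text{at every blow-up point outside }\Gamma .
\end{equation}
A \emph{bubble} is a sequence $(x,\ep)$ with $x\to\bar x\in\R^N$, $\ep\to0$, $\nabla u(x)=0$ and
\[
\ep^\nu u(x+\ep\,\cdot)\to AU\ \text{ in }C^2_{loc},\qquad A=K(\bar x)^{-\nu/2}.
\]
Then $x$ is an isolated critical point of $u$. So in setting (II) we have $x''=0$.

\begin{lemma}\label{l:sel}
Suppose the balls $B_\rho(y_0)$ stay bounded and $u(y_0)\rho^\nu\to\infty$. Then there are a bubble $(x,\ep)$ and a ball $B_{\rho'}(x)\subset B_\rho(y_0)$ such that
\[
u(x)\ge u(y_0),\qquad u(x)\rho'^s\ge c\,u(y_0)\rho^s,\qquad \ep=o(\rho'),\qquad u\le Cu(x)\ \text{ in }B_{\rho'}(x).
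\]
\end{lemma}

\begin{proof}
Let $y_1$ maximize $u(y)(\rho-|y-y_0|)^s$ in $B_\rho(y_0)$, and let $2\rho_1=\rho-|y_1-y_0|$. Then $u(y_1)\ge u(y_0)$, $u(y_1)(2\rho_1)^s\ge u(y_0)\rho^s$, and $u\le2^su(y_1)$ in $B_{\rho_1}(y_1)$. In particular $u(y_1)\rho_1^\nu\to\infty$. Rescale about $y_1$ by the length $u(y_1)^{-1/\nu}$ and apply \cite{CGS}. The limit has a non-degenerate maximum, which gives $x$. Take $\rho'=\rho_1/2$.
\end{proof}

In particular, every finite blow-up point is the limit of a bubble.

For a bubble, let $r$ be the largest number in $(0,1]$ with $u\le2AU_{x,\ep}$ in $B_r(x)$, and put
\[
\beta=\ep^\nu r^{-s},\qquad I=\ep^\nu\beta=(\ep/r)^s\to0,\qquad w(Y)=\frac{u(x+rY)}{Ac_N\beta}.
\]
In $B_1$ we have $w\le2|Y|^{-s}$ and $|\Delta w|\le C(\ep/r)^2w^p$, and $-\Delta w\to b\delta_0$ by dominated convergence. Hence
\begin{equation}\label{h}
w\to|Y|^{-s}+h\ \text{ in }C^1_{loc}(B_1\setminus\{0\}),\qquad \Delta h=0\ \text{ in }B_1 .
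\end{equation}
In $u=G*(Ku^p)$, keep only the integral over $B_{L\ep}(x)$ and let $L\to\infty$. This shows $h\ge0$.

\begin{lemma}\label{l:alt}
Along a subsequence, one of the following holds:
\begin{itemize}
\item[(i)] $h\equiv0$ and $\ep^m=o(I)$;
\item[(ii)] $h(0)>0$, $z(x)=o(\ep)$ and $h(0)I=(\kappa+o(1))\ep^m$.
\end{itemize}
In both cases $r\to0$. If $u\le C\ep^{-\nu}$ in $B_{2r}(x)$, then {\rm(ii)} holds.
\end{lemma}

\begin{proof}
Lemma~\ref{l:poh} on $B=B_{r/2}(x)$ and \eqref{h} give
\begin{equation}\label{two}
\ep\Bigl|\int_Bu^{2^*}\nabla K\Bigr|=o(I),\qquad -\int_Bu^{2^*}(y-x)\cdot\nabla K=\bigl(NbA^2c_N^2h(0)+o(1)\bigr)I .
\end{equation}
The integrals can be evaluated by dominated convergence, because $u\le CU_{x,\ep}$ in $B$ and $m<N$.

Let $\bar x\notin\Gamma$. The first relation gives $\ep|\nabla K(x)|\le o(I)+C\ep^2$. The second integral equals $o(\ep|\nabla K(x)|)+(c\Delta K(\bar x)+o(1))\ep^2$ with $c>0$. So, for some $c'>0$,
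\[
(h(0)+o(1))I+(c'\Delta K(\bar x)+o(1))\ep^2=0 .
\]
Either alternative in \eqref{star} now gives $\ep^2=o(I)$ and $h(0)=0$. This is (i).

Let $\bar x\in\Gamma$ and $t=|z(x)|$; recall that $z(x)\in E$. If $t/\ep\to\infty$, the first left side in \eqref{two} is at least $c\ep t^{m-1}$ and the second is $O(\ep t^{m-1})$. Again (i) holds. Otherwise $z(x)/\ep\to\xi\in E$, and the two left sides are $(|\nabla_\xi M(\xi,1)|+o(1))\ep^m$ and $O(\ep^m)$. If $\ep^m=o(I)$ we get (i). If $I\le C\ep^m$, then $\xi=0$ by \eqref{M}. The second left side is then $(mM_0+o(1))\ep^m$, and we get (ii). In all cases $I\ge c\ep^m$, so $r\le C\ep^{1-m/s}\to0$.

Now suppose $u\le C\ep^{-\nu}$ in $B_{2r}(x)$. Since $r<1$, there is $y_0\in\partial B_r(x)$ with $u(y_0)=2AU_{x,\ep}(y_0)$. If $r^\nu u$ is bounded in $B_{r/4}(y_0)$, Harnack's inequality shows that $w$ converges uniformly near $\lim(y_0-x)/r$. The limit equals $2$ at that point, so $h\not\equiv0$. If $r^\nu u$ is unbounded there, Lemma~\ref{l:sel} gives a bubble $(\tilde x,\tilde\ep)$ in $B_{r/2}(y_0)$ with $c\ep\le\tilde\ep=o(r)$. The ball $B_{\tilde\ep}(\tilde x)$ contributes a further $c\beta$ to $G*(Ku^p)$ in $B_r(x)$. So again $h\not\equiv0$.
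\end{proof}

\begin{proposition}\label{p:ii}
Alternative {\rm(i)} never occurs. All blow-up points lie on $\Gamma$.
\end{proposition}

\begin{proof}
Suppose (i) holds. By Lemma~\ref{l:alt}, there is $y_0\in B_{2r}(x)$ with $\ep^\nu u(y_0)\to\infty$. Lemma~\ref{l:sel} in $B_r(y_0)$ gives a bubble $(\tilde x,\tilde\ep)$ and a radius $\rho'$ with
\[
\tilde\ep=o(\ep),\qquad \tilde\ep^\nu\rho'^{-s}=o(\beta),\qquad u\le C\tilde\ep^{-\nu}\ \text{ in }B_{\rho'}(\tilde x).
\]
By \eqref{sh}, $u\ge c\beta$ in $B_{3r}(x)$. Hence the new bubble has $\tilde r=o(\rho')$ and $\tilde\beta\ge c\beta$. By the last part of Lemma~\ref{l:alt} it satisfies (ii). Since $m\ge\nu$,
\[
\beta\le C\tilde\beta\le C\tilde\ep^{m-\nu}\le C\ep^{m-\nu}.
\]
This says $I\le C\ep^m$, contradicting (i).

So all bubbles converge to $\Gamma$. The argument is local, and after a Kelvin transform it also excludes blow-up at $\infty$.
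\end{proof}

Thus $u\le CU$ outside any neighborhood of $\Gamma$. If $\gamma>0$, then $u\le C\beta\to0$ on $\partial B_r(x)$, and Green's formula gives $\int(1+|y|)^{-s}u^p\to0$. By elliptic estimates,
\begin{equation}\label{van}
u\to0\quad\text{uniformly outside every neighborhood of }\Gamma .
\end{equation}
If $\gamma=0$, we assume \eqref{van} from now on.

\begin{proposition}\label{p:dec}
For large $n$ there are finitely many pairs $(x_j,\ep_j)$ such that every sequence of them has a subsequence which is a bubble. Put $q_j=\ep_j^\nu$, $U_j=U_{x_j,\ep_j}$ and $\Phi_j(y)=\sum_{i\ne j}q_i|y-x_i|^{-s}$. Uniformly in $y\in\R^N$ and in $i\ne j$,
\begin{gather}
u=(1+o(1))\sum_jU_j,\qquad u(y)\le C\dist(y,\{x_j\})^{-\nu},\label{dec}\\
z(x_j)=o(\ep_j),\qquad \ep_j=o(|x_i-x_j|),\label{sep}\\
\Phi_j(x_j)=(\kappa+o(1))q_j^\gamma,\qquad (X\cdot\nabla\Phi_j)(x_j)=o\bigl(q_j^{\gamma-(1-\gamma)/s}\bigr).\label{bal}
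\end{gather}
\end{proposition}

\begin{proof}
Uniformity will follow because the arguments apply to every sequence of indices.

{\bf Step 1.} Call $x$ a peak if $u(x)\ge1$ and $u\le u(x)$ in $B_\ell(x)$, where $\ell=u(x)^{-1/\nu}$. The center of a bubble is a peak for large $n$.

Conversely, take a sequence of peaks. By Harnack's inequality and \eqref{sh}, $u\ge c_L\ell^{-\nu}$ in $B_{L\ell}(x)$ for each $L$. So $\ell\to0$ by \eqref{van}. If $\ell^\nu u$ were unbounded in some $B_{L\ell}(x)$, there would be a bubble $(\tilde x,\tilde\ep)$ with $|\tilde x-x|\le C\ell$ and $\tilde\ep=o(\ell)$. By (ii), $\tilde\beta\le C$. So $u=o(\ell^{-\nu})$ at distance $\min(\tilde r,\ell)$ from $\tilde x$, a contradiction. By \cite{CGS}, $x$ is therefore the center of a bubble.

Let $x_j$ be the peaks, with $u(x_j)=c_N\ep_j^{-\nu}$. Since $U$ has only one critical point, which is non-degenerate, \eqref{sep} holds. In particular the number of peaks is finite. Lemma~\ref{l:sel} gives the second estimate in \eqref{dec}. If $|x_i-x_j|<r_j$, then $u(x_i)\le2U_j(x_i)$ yields $|x_i-x_j|^2\le C\ep_i\ep_j$, which is impossible. So the balls $B_j=B_{r_j/2}(x_j)$ are disjoint.

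{\bf Step 2.} Let $y\notin\bigcup B_i$, and let $x_j$ be the nearest peak. By Harnack's inequality and \eqref{sh}, $u\ge c\,u(y)$ in the ball of center $y$ and radius $|y-x_j|$. This ball meets $\partial B_j$, so $u(y)\le C\beta_j\le C$. Now write
\[
Ku^p=\sum_j(1+\eta_j)U_j^p+Vu,\qquad \eta_j=\frac{Ku^p}{U_j^p}\mathbf 1_{B_j}-1,\qquad V=Ku^{p-1}\mathbf 1_{\R^N\setminus\bigcup B_j}.
\]
We have $V\le C(1+|y|)^{-4}$ and $V\to0$ a.e. The functions $\eta_j(x_j+\ep_j\cdot)$ are bounded and tend to zero pointwise. By Lemma~\ref{l:A}(b), $\|V\|_\cK+\max_j\|\eta_jU_j^{p-1}\|_\cK\to0$. By Lemma~\ref{l:A}(a),
\[
\Bigl|u-\sum_jU_j\Bigr|\le o(1)\sum_jU_j+o(1)u .
\]
This proves \eqref{dec}.

{\bf Step 3.} Compare \eqref{dec} with \eqref{h} on $\partial B_j$. The harmonic functions $\Phi_j(x_j+r_j\cdot)/\beta_j$ converge to $h$ in $B_{1/2}$. So (ii) gives the first relation in \eqref{bal}, and $r_j\sim q_j^{(1-\gamma)/s}$. The flux of $\TT X$ out of $B_j$ is zero, so $X(\bar x)\cdot\nabla h(0)=0$. This is the second relation.
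\end{proof}

\section{The location of the bubbles}

The limit form of \eqref{bal} is the system in the next theorem.

\begin{theorem}\label{t:L}
Let $s\ge3$ be an integer and $0\le\gamma<1$, with $\gamma\ge\frac13$ if $s=3$. Let $\mathcal C\subset\R$ be countable and nonempty. Let $(q_x)_{x\in\mathcal C}$ be positive and bounded, and suppose that for all $x\in\mathcal C$
\begin{equation}\label{sys}
\sum_{y\ne x}\frac{q_y}{|x-y|^s}=q_x^\gamma,\qquad\quad \sum_{y>x}\frac{q_y}{(y-x)^{s+1}}=\sum_{y<x}\frac{q_y}{(x-y)^{s+1}} .
\end{equation}
Then all $q_x$ equal some $q$, and $\mathcal C$ is a translate of $(2\zeta q^{1-\gamma})^{1/s}\,\mathbb Z$.
\end{theorem}

We first prove a sharp comparison with the lattice sum.

\begin{lemma}\label{l:S}
For a sequence $(a_l)_{l\ge0}$ with $a_0=1$, let $y_l=\sum_{i=0}^{l-1}a_ia_{i+1}$ and $S=\sum_{l\ge1}a_l^{s+1}y_l^{-s}$. If all $a_l\in[\frac45,1]$, then $S\le\zeta$. If all $a_l\in[1,\frac54]$, then $S\ge\zeta$.
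\end{lemma}

\begin{proof}
By dominated convergence we may assume $a_l=1$ for $l>n$. It suffices to show that replacing $a_n$ by $1$ does not decrease $S$ in the first case and does not increase it in the second. Let $a'=a_{n-1}$ and $D=y_{n-1}+a'\ge1$. As a function of $a=a_n$, the sum of the terms with $l\ge n$ is
\[
g(a)=\frac{a^{s+1}}{(D+a'(a-1))^s}+\sum_{i\ge1}\frac1{(D+i+(a'+1)(a-1))^s},
\]
which is convex. We shall use the midpoint inequality $\sum_{i\ge1}s(t+i)^{-s-1}\le(t+\frac12)^{-s}$.

In the first case we need $g(\frac45)\le g(1)$. With $v=1/D\in(0,1]$, using $a'\le1$,
\[
D^s\bigl(g(\tfrac45)-g(1)\bigr)\le(\tfrac45)^{s+1}(1-\tfrac v5)^{-s}+\int_{1/10}^{1/2}(1+vt)^{-s}\,dt-1 .
\]
The right side is convex in $v$. At $v=0$ it is at most $(\frac45)^4+\frac25-1<0$. At $v=1$ it is at most $\frac45+\frac12(1.1^{-2}-1.5^{-2})-1<0$.

In the second case we need $g'(1)\ge0$. We have
\[
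g'(1)\ge(s+1)D^{-s}-sa'D^{-s-1}-(a'+1)(D+\tfrac12)^{-s}.
\]
If $n=1$, then $D=a'=1$ and the right side is $1-2(\frac23)^s>0$. If $n\ge2$, then $D\ge2a'$ and it is at least $(\frac s2+1-\frac94)D^{-s}>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:L}]
By scaling we may assume $\sup q_x=1$. Put
\[
a_x=q_x^{1/(s+1)},\quad a_-=\inf a_x,\quad a_+=\sup a_x,\quad \sigma=(s+1)\gamma+s-1,\quad T_{xy}=\frac{q_xq_y}{|x-y|^{s+1}} .
\]

{\bf Step 1.} We claim that $a_->\frac45$.

The first equation gives $q_x\le q_x^{1/s}\le|x-y|$ for $y\ne x$. Hence an interval of length $t$ carries charge at most $t+1$. Moreover,
\begin{equation}\label{mass}
\sum_{x<y\le x+t}q_y\le\sum_{x<y\le x+t}q_y^{1/s}\le t\qquad(x\in\mathcal C),
\end{equation}
and likewise on the left of $x$. Define
\[
F_x=\sum_{y>x}T_{xy}=\sum_{y<x}T_{xy},\qquad B_x=\sum_{w<x<y}T_{wy}.
\]
Then $F_x\le q_x^{1-1/s}\le q_x^{1/s}$. By \eqref{mass}, $B_x\le\frac1s\sum_{w<x}q_w(x-w)^{-s}$. Averaging with the symmetric bound gives $B_x\le q_x^\gamma/(2s)$.

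Multiply the second equation by the charge and sum over the points of $(x,x']$. The sum converges absolutely by \eqref{mass}, and the internal terms cancel. We find that
\begin{equation}\label{T}
T:=\sum_{w\le x<y}T_{wy}=F_x+B_x\quad\text{is independent of }x\in\mathcal C .
\end{equation}

To bound $T$ from below, use $t^{-s}\le\frac54t^{-s-1}+\varphi(t)$, where $\varphi(t)=(t-\frac54)_+t^{-s-1}$. The superlevel sets of $\varphi$ are intervals. So, on either side of $x$,
\[
\sum q_y\varphi(|x-y|)\le\int\varphi+\max\varphi=\frac{(4/5)^{s-1}}{s(s-1)}+\frac{(4/5)^ss^s}{(s+1)^{s+1}}=:\mu_s ,
\]
and $\mu_s$ decreases with $s$. One side contributes at least $q_x^\gamma/2$ to the first equation. Letting $q_x\to1$ we obtain $T\ge\frac45(\frac12-\mu_s)$. Thus
\begin{equation}\label{Tlow}
T>0.2714\ \text{ if }s=3,\qquad T>0.339\ \text{ if }s\ge4 .
\end{equation}
In particular $q_x^{1/s}\ge F_x\ge T-\frac1{2s}>0.1$. So $a_->0$ and $\mathcal C$ is uniformly discrete. By \eqref{sys} it is unbounded in both directions.

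Since $T_{xy}\le F_x$, we have $|x-y|\ge a_-^2F_x^{-1/(s+1)}$. Hence
$q_x^{1+\gamma}=\sum_yT_{xy}|x-y|\ge2a_-^2F_x^{s/(s+1)}$.
Letting $a_x\to a_-$ in \eqref{T} gives
\[
T\le\bigl(\tfrac12a_-^\sigma\bigr)^{1+1/s}+\frac{a_-^{(s+1)\gamma}}{2s}.
\]
Suppose $a_-\le\frac45$. If $s=3$, the right side is at most $2^{-4/3}(\frac45)^{40/9}+\frac16(\frac45)^{4/3}<0.1473+0.1238=0.2711$. If $s\ge4$, it is less than $0.31$. Both bounds contradict \eqref{Tlow}.

{\bf Step 2.} Enumerate $\mathcal C$ increasingly as $(x_j)_{j\in\mathbb Z}$. Put
\[
\rho=\frac{a_+}{a_-}<\frac54,\qquad \tau_j=\frac{a_ja_{j+1}}{x_{j+1}-x_j},\qquad \tau_-=\inf\tau_j,\qquad\tau_+=\sup\tau_j .
\]
The contribution of each side of $x_j$ to the first sum in \eqref{sys} lies between $\tau_-^sS$ and $\tau_+^sS$. Here $S$ is formed from $(a_{j\pm l})_{l\ge0}$ as in Lemma~\ref{l:S}; it is homogeneous of degree $1-s$. Let $a_j\to a_+$, and then $a_j\to a_-$. The lemma gives $a_+^\sigma\le2\zeta\tau_+^s$ and $a_-^\sigma\ge2\zeta\tau_-^s$. Hence
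\begin{equation}\label{I1}
\rho^\sigma\tau_-^s\le\tau_+^s .
\end{equation}

{\bf Step 3.} If $l-i=n\ge2$, then
\[
\frac{\tau_-}{2\rho+(n-2)\rho^2}\le\frac{a_ia_l}{x_l-x_i}\le\frac{\tau_+}{2\rho^{-1}+(n-2)\rho^{-2}} .
\]
Each gap is spanned by $n$ such pairs. Introduce the increasing convex function
\[
H(\rho)=\sum_{n\ge2}n\Bigl(\frac{\rho^2}{n-2+2\rho}\Bigr)^{s+1},\qquad\rho>0 .
\]
By \eqref{T},
\begin{equation}\label{I2}
\tau_+^{s+1}+H(1/\rho)\,\tau_-^{s+1}\le T\le\tau_-^{s+1}+H(\rho)\,\tau_+^{s+1}.
\end{equation}
We have $H(1)=\zeta-1$ and
\begin{equation}\label{H1}
H'(1)=2(s+1)\sum_{n\ge2}\frac{n-1}{n^{s+1}}\le8\sum_{n\ge2}\frac{n-1}{n^4}<0.96<\tfrac54(2-\zeta).
\end{equation}
By convexity, $0<1-H(1/\rho)\le2-\zeta+H'(1)(\rho-1)\le(2-\zeta)\rho^{5/4}$. So \eqref{I1} and \eqref{I2} give
\[
1\le\Xi(\rho):=H(\rho)+(2-\zeta)\rho^{\frac54-\frac{\sigma(s+1)}s}.
\]

The function $\Xi$ is convex and $\Xi(1)=1$. We check that $\Xi(\frac54)<1$. Let $s=3$. The terms of $H(\frac54)$ with $n\le5$ add up to less than $0.516$, and the others to less than $(\frac54)^8/72<0.083$. The second term of $\Xi(\frac54)$ is at most $0.798\,(\frac45)^{115/36}<0.392$. The total is less than $1$. Let $s\ge4$. Then $H(\frac54)<\frac58\cdot0.6$ and $\sigma(s+1)/s\ge\frac{15}4$, so $\Xi(\frac54)<0.375+(\frac45)^{5/2}<1$.

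Thus $\Xi<1$ on $(1,\frac54]$, and $\rho=1$. Now \eqref{I2} gives $\tau_+=\tau_-$. The charges and the gaps are constant, and \eqref{sys} determines the gap.
\end{proof}

The same inequalities give a linear Liouville theorem.

\begin{lemma}\label{l:lin}
Let $s,\gamma$ be as in Theorem~\ref{t:L}. Consider the system
\[
\sum_{i\ne j}\frac{q_i}{|x_i-x_j|^s}=2\zeta q_j^\gamma,\qquad \sum_{i\le j<l}\frac{q_iq_l}{(x_l-x_i)^{s+1}}=T\qquad(j\in\mathbb Z)
\]
in the unknowns $q_j$, $d_j=x_{j+1}-x_j$ and $T$. Let $(\dot q_j,\dot d_j,\dot T)$ be a bounded solution of its linearization at $q_j=d_j=1$, $T=\zeta$. Then $\dot d_j=c\,\dot T$ and $\dot q_j=\frac s{1-\gamma}\dot d_j$ for all $j$, where $c=c(s,\gamma)>0$.
\end{lemma}

\begin{proof}
The configuration $(1+\eta\dot q_j,1+\eta\dot d_j)$ solves the system up to $O(\eta^2)$, uniformly in $j$. So \eqref{I1} and \eqref{I2} hold for it up to $O(\eta^2)$. As $\eta\downarrow0$, write $\rho=1+\eta\alpha+O(\eta^2)$ and $\tau_+/\tau_-=1+\eta\vartheta+O(\eta^2)$, where $\alpha,\vartheta\ge0$ are the oscillations of $\dot a_j$ and $\dot\tau_j$. With \eqref{H1} we obtain
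\[
\sigma\alpha\le s\vartheta,\qquad (s+1)\vartheta\le\tfrac52\alpha .
\]
Since $\sigma(s+1)/s\ge\frac{15}4$, this forces $\alpha=\vartheta=0$. Thus $\dot q_j=\dot q$ and $\dot d_j=\dot d$ are constant. The equations reduce to $(1-\gamma)\dot q=s\dot d$ and $\dot T=\zeta\bigl(\frac{2s}{1-\gamma}-s-1\bigr)\dot d$.
\end{proof}

We shall need the flux of a line of charges. Let $V=\sum_j\la_j|Y-t_je_2|^{-s}$, with $\la_j$ bounded and $t_{j+1}-t_j\ge c>0$. For $t_0<t<t_1$,
\begin{equation}\label{flux}
\int_{\{Y_2=t\}}\Bigl((\partial_2V)^2-\frac12|\nabla V|^2\Bigr)=-sb\sum_{i\le0<l}\frac{\la_i\la_l}{(t_l-t_i)^{s+1}} .
\end{equation}
For finitely many charges this is Lemma~\ref{l:poh} in $\{Y_2<t\}$. The general case follows by dominated convergence.

For a positive integer $k$, define $d$, $q_*$ and $\ep_*$ by
\begin{equation}\label{scales}
d=2\pi/k,\qquad 2\zeta q_*^{1-\gamma}=\kappa d^s,\qquad \ep_*^\nu=q_* .
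\end{equation}

\begin{proposition}\label{p:reg}
In Proposition~\ref{p:dec}, let $k$ be the number of bubbles, and order them by their angles $\theta_j$, with $\theta_{j+k}=\theta_j+2\pi$. Then $k\to\infty$ and, uniformly in $j$,
\[
\theta_{j+1}-\theta_j=(1+o(1))d,\qquad q_j=(1+o(1))q_* .
\]
\end{proposition}

\begin{proof}
Let $\bar q=\max q_j$ and $\ell=(\bar q^{1-\gamma}/\kappa)^{1/s}\to0$. By \eqref{sep}, projecting the points onto $\Gamma$ changes $x_i-x_j$ by $o(|x_i-x_j|)$. In particular the angles are distinct. Take any bubble with charge at least $\bar q/2$, give it the index $0$, and rotate so that $\theta_0=0$. Put $\la_j=q_j/\bar q$ and $t_j=\theta_j/\ell$, for $\theta_j\in(-\pi,\pi]$.

{\bf Step 1.} By \eqref{bal}, $\la_i\le2|t_i-t_j|^s$ for $i\ne j$. Hence $\sum\la_j^{1/s}\le C$ over each unit interval. This has three consequences. The charges below $\eta$ in a unit interval have total at most $C\eta^{1-1/s}$. The points at distance more than $L$ contribute $O(L^{1-s})$ to the rescaled sums in \eqref{bal}. A charge that does not tend to zero stays away from all the others.

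So, along a subsequence, the non-vanishing charges converge to a solution of \eqref{sys}. By Theorem~\ref{t:L} it is a lattice with charge $q=\lim\la_0\in[\frac12,1]$.

Suppose $\la_i\to0$ while $t_i$ stays bounded. Then $\lim t_i$ is not a lattice point, and it is within half a gap of one. The potential of the lattice there is at least $2^sq^\gamma/(2\zeta)>q^\gamma$. But \eqref{bal} bounds this potential by $\lim\la_i^\gamma\le q^\gamma$. So there are no such points, and
\begin{equation}\label{loc}
\la_j\to q,\qquad t_j\to j\,(2\zeta q^{1-\gamma})^{1/s}\qquad\text{for each fixed }j .
\end{equation}

{\bf Step 2.} Let $\Pi_\theta$ be the half-hyperplane of points with angle $\theta$. By \eqref{P1} and the decay of $u$,
\begin{equation}\label{J}
J(\theta)=\int_{\Pi_\theta}\TT X\cdot\frac X{|X|}
\end{equation}
does not depend on $\theta$. We compute it at $\theta=\theta_1/2$, measuring lengths in units of $\ell$ from the point $e_1\in\Gamma$.

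By \eqref{dec} and \eqref{loc}, $\hat u=\ell^su/(c_N\bar q)$ converges to the potential of the lattice, in $C^1_{loc}$ away from the lattice. On $\Pi_\theta$ let $\varrho=1+|z|/\ell$. There \eqref{dec} and gradient estimates give
\begin{equation}\label{dom}
\hat u+\varrho|\nabla\hat u|\le C\sum_j\frac{\la_j}{(\varrho+|t_j|)^s}\le\frac{C\varrho^{1-s}}{1+\ell\varrho},\qquad |X|\le1+\ell\varrho ,
\end{equation}
where we used $\sum\la_j\le C/\ell$. The factor $\ell^2u^{p-1}$ is at most $C\varrho^{-2}$ and tends to zero pointwise. So the rescaled integrand is at most $C\varrho^{-2s}$, which is integrable in dimension $s+1$. By \eqref{flux},
\[
\frac{\ell^{s+1}J}{\bar q^2}\to-c\,q^{\,2-(1-\gamma)(s+1)/s},\qquad c=c(N)>0 .
\]
The exponent is positive, and the left side does not depend on the chosen bubble. Comparing with a bubble of charge $\bar q$, we get $q=1$.

Thus $q_j\ge\bar q/2$ implies that both $q_j$ and $q_{j+1}$ are $(1+o(1))\bar q$, uniformly. By induction this holds for all $j$. By \eqref{loc}, all gaps are $(1+o(1))(2\zeta)^{1/s}\ell$. Their sum is $2\pi$, and the result follows.
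\end{proof}

\section{The uniqueness of the solutions}

Until Proposition~\ref{p:un}, any $m\in[2,N-2)$ is allowed. Let $k$ be large, and let $d,q_*,\ep_*$ be as in \eqref{scales}. Put $\delta=\ep_*/d\sim d^{m/(s-m)}$. Fix $\Lambda>1$. A \emph{configuration} is $P=(\theta_j,\la_j,\xi_j)_{j\in\mathbb Z}$, with $\theta_{j+k}=\theta_j+2\pi$, with $\la_j,\xi_j$ of period $k$, and with
\[
\tfrac34d\le\theta_{j+1}-\theta_j\le\tfrac54d,\qquad \Lambda^{-1}\le\la_j\le\Lambda,\qquad \xi_j\in E,\quad|\xi_j|\le1 .
\]
Let $x_j$ have angle $\theta_j$ and $z(x_j)=\ep_*\xi_j$. Put $\ep_j=\ep_*\la_j^{1/\nu}$, $U_j=U_{x_j,\ep_j}$ and $W=\sum U_j$. Sums run over $\mathbb Z/k\mathbb Z$, and $|j|$ is the distance to $0$ in this group.

We use two weights, $\omega_j=1$ and $\omega_j=1+|j|$. For either one define
\[
W_\omega=\sum_j\omega_jU_j,\qquad \|\phi\|_*=\sup\frac{|\phi|}{W_\omega},\qquad \|f\|_{**}=\Bigl\|\frac f{W_\omega}\Bigr\|_\cK .
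\]
By Lemma~\ref{l:A}(a), $\|G*f\|_*\le C\|f\|_{**}$.

Let $\varrho=\delta+\dist(y,\{x_j\})/d$ and $\mathcal E=\min\{1,\varrho^s+d^2\varrho^2\}$. Note that $\omega_i\le(1+|i-j|)\omega_j$ and $s\ge3$. So if $x_j$ is the center nearest to $y$,
\begin{equation}\label{E1}
|K-1|\le C\mathcal E,\qquad \sum_{i\ne j}\omega_iU_i\le C\mathcal EW_\omega,\qquad W_\omega\le C\omega_jU_j\ \text{ if }\varrho\le1 .
\end{equation}
Also $d^2W^{p-1}\le C\delta^2\varrho^{-4}$ for $\varrho\le1$. For $\varrho\ge1$ we have $W\le Cq_*d^{-s}\varrho^{1-s}$, so $d^2W^{p-1}\le C\delta^2\varrho^{-8/3}$. Sum over dyadic values of $\varrho$, using Lemma~\ref{l:A}(c) and $d^2|\log\delta|\le C$. This gives
\begin{equation}\label{E2}
\|W^{p-1}\mathbf 1_{\{\varrho\ge L\delta\}}\|_\cK\le C(L^{-2}+\delta^2)\quad(L\ge1),\qquad \|\mathcal EW^{p-1}\|_\cK\le C\delta^2 .
\end{equation}

Let $\psi_0=\nu U+y\cdot\nabla U$ and $\psi_l=\partial_lU$ for $1\le l\le N$. These functions span the kernel of $-\Delta-pU^{p-1}$ in $D^{1,2}$ \cite{BE}. Fix a nonzero radial $\chi\in C_c^\infty(B_1)$ with $\chi\ge0$, and let $Z_{j,l}=\ep_j^{-\nu-2}(\chi\psi_l)((y-x_j)/\ep_j)$.

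\begin{lemma}\label{l:inv}
Let $k$ be large and let $f$ be continuous with $\|f\|_{**}<\infty$. The problem
\[
-\Delta\phi-pKW^{p-1}\phi=f+\sum_{j,l}c_{j,l}Z_{j,l},\qquad \int\phi Z_{j,l}=g_{j,l}
\]
has a unique solution $(\phi,c)$ with $\|\phi\|_*<\infty$. With $C$ independent of $k$ and $P$,
\[
\|\phi\|_*+\max\frac{|c_{j,l}|}{\omega_j}\le C\Bigl(\|f\|_{**}+\max\frac{|g_{j,l}|}{\omega_j}\Bigr).
\]
\end{lemma}

\begin{proof}
By the Fredholm alternative it suffices to prove the estimate. Suppose that, as $k\to\infty$, its left side is $1$ and the bracket on the right tends to $0$.

Take any indices $j=j_k$. A subsequence of $\omega_j^{-1}\ep_j^\nu\phi(x_j+\ep_j\cdot)$ converges locally uniformly to some $\phi_\infty$ with
\[
|\phi_\infty|\le CU,\qquad -\Delta\phi_\infty-pU^{p-1}\phi_\infty=\sum_lc_l\chi\psi_l,\qquad \int\phi_\infty\chi\psi_l=0,
\]
where $c_l=\lim c_{j,l}/\omega_j$. Testing with $\psi_l$ gives $c_l=0$, and then $\phi_\infty=0$.

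Hence $\max|c_{j,l}|/\omega_j\to0$, and $|\phi|=o(W_\omega)$ in $\{\varrho\le L\delta\}$ for each $L$. Green's formula and \eqref{E2} now give $\|\phi\|_*\le CL^{-2}+o(1)$. For large $L$ this is a contradiction.
\end{proof}

A variation $\dot P$ of $P$ is \emph{admissible} if
\[
\dot\theta_0=0,\qquad |\dot\theta_{j+1}-\dot\theta_j|\le d,\qquad |\dot\la_j|\le1,\qquad|\dot\xi_j|\le1 .
\]
A dot denotes the derivative in the direction $\dot P$.

\begin{lemma}\label{l:red}
There is $\eta_0>0$ such that, for large $k$ and every $P$, the problem
\begin{equation}\label{proj}
-\Delta u=Ku^p+\sum_jf_j,\qquad f_j=\sum_lc_{j,l}Z_{j,l},\qquad \int(u-U_j)Z_{j,l}=0
\end{equation}
has exactly one solution $u_P=W+\phi$ with $|\phi|\le\eta_0W$. It is $C^1$ in $P$, and $|\phi|\le C\delta^2W$. For admissible $\dot P$ we have $|\dot\phi|\le C\delta W_\omega$, with $\omega_j=1+|j|$.
\end{lemma}

\begin{proof}
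First take $\omega_j=1$. The function $\phi$ must solve the problem of Lemma~\ref{l:inv} with $g_{j,l}=-\sum_{i\ne j}\int U_iZ_{j,l}=O(\delta^s)$ and
\[
f=KW^p-\sum_jU_j^p+\mathcal R(\phi),\qquad \mathcal R(\phi)=K\bigl((W+\phi)^p-W^p-pW^{p-1}\phi\bigr).
\]
By \eqref{E1}, $|KW^p-\sum U_j^p|\le C\mathcal EW^p$, so this term has norm $O(\delta^2)$. For $\|\phi_i\|_*\le\frac12$,
\[
\|\mathcal R(\phi_1)-\mathcal R(\phi_2)\|_{**}\le C(\|\phi_1\|_*+\|\phi_2\|_*)\|\phi_1-\phi_2\|_* .
\]
The contraction principle gives existence, uniqueness and $\|\phi\|_*+\max|c_{j,l}|\le C\delta^2$. The implicit function theorem gives the $C^1$ dependence.

Now take $\omega_j=1+|j|$. Then $|\dot U_j|\le C\delta^{-1}\omega_jU_j$ and $|\dot Z_{j,l}|\le C\delta^{-1}\omega_jU_j^p$. Differentiating \eqref{proj}, we see that $(\dot\phi,\dot c)$ solves the linear problem with $g_{j,l}=O(\delta\omega_j)$ and
\[
f=p\sum_j\bigl(Ku^{p-1}-U_j^{p-1}\bigr)\dot U_j+\sum_{j,l}c_{j,l}\dot Z_{j,l}+pK(u^{p-1}-W^{p-1})\dot\phi .
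\]
Separate the nearest bubble from the others and use \eqref{E1}. This gives
\[
|f|\le C\bigl(\delta^{-1}(\mathcal E+\delta^2)+\delta^2\|\dot\phi\|_*\bigr)W^{p-1}W_\omega .
\]
By \eqref{E2} and Lemma~\ref{l:inv}, $\|\dot\phi\|_*\le C\delta+C\delta^2\|\dot\phi\|_*$.
\end{proof}

By uniqueness, $P\mapsto u_P$ commutes with rotations and reflections of $y'$. In setting (II), $u_P$ and the $f_j$ are radial in $y''$.

Let $\bar x_j\in\Gamma$ have angle $\theta_j$, and regard $e\in E$ as a vector normal to $\Gamma$ at $\bar x_j$. With $u=u_P$ and $J$ as in \eqref{J}, define $\mathcal D_j,\mathcal T_j\in\R$ and $\mathcal N_j\in E$ by
\begin{gather*}
\mathcal D_j=\frac{d^s}{b\nu c_N^2q_*^2}\int f_j\bigl((y-\bar x_j)\cdot\nabla u+\nu u\bigr),\qquad \mathcal N_j\cdot e=-2^*\ep_*^{1-m}\int f_j\,\partial_eu,\\
\mathcal T_j=-\frac{d^{s+1}}{sbc_N^2q_*^2}\,J\Bigl(\frac{\theta_j+\theta_{j+1}}2\Bigr).
\end{gather*}
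We claim that $u_P$ solves \eqref{eq} if and only if
\begin{equation}\label{red}
\mathcal D_j=0,\qquad\mathcal N_j=0,\qquad\mathcal T_j=\mathcal T_{j-1}\qquad\text{for all }j .
\end{equation}
Indeed, by \eqref{P1}, $\mathcal T_j-\mathcal T_{j-1}$ is a nonzero multiple of $\int f_jX\cdot\nabla u$. In setting (II), $\int f_j\nabla_{y''}u=0$ by symmetry. So \eqref{red} says that $f_j$ is orthogonal to $N+1$ functions. After rescaling at $x_j$, these converge in $B_1$ to a basis of the span of the $\psi_l$. Hence \eqref{red} is equivalent to the vanishing of all $c_{j,l}$.

\begin{lemma}\label{l:lim}
Let $k\to\infty$, $\theta_0=0$, and let $\dot P$ be admissible. Suppose that, for each fixed $j\in\mathbb Z$, the quantities $t_j=\theta_j/d$, $\la_j$, $\xi_j$ and their variations converge. Denote the limits by the same letters. Then
\begin{gather*}
\mathcal D_0\to\la_0\sum_{j\ne0}\frac{\la_j}{|t_j|^s}-\frac{2\zeta}{M_0}M(\xi_0,\la_0^{1/\nu}),\qquad \mathcal N_0\cdot e\to e\cdot\nabla_\xi M(\xi_0,\la_0^{1/\nu}),\\
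\mathcal T_0\to\sum_{i\le0<l}\frac{\la_i\la_l}{(t_l-t_i)^{s+1}} .
\end{gather*}
Moreover, $\dot{\mathcal D}_0,\dot{\mathcal N}_0,\dot{\mathcal T}_0$ converge to the variations of these limits.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:poh}, $\mathcal D_0$ and $\mathcal N_0$ are sums of an integral over $B=B_{d/4}(\bar x_0)$ and a flux through $\partial B$. The ball does not move, since $\dot\theta_0=0$. The half-hyperplane in $\mathcal T_0$ may also be kept fixed, since $J$ is locally constant there.

In $B$, Lemma~\ref{l:red} and \eqref{E1} give $u+|\dot u|\le CU_0$. At the scale $\ep_*$ about $\bar x_0$, the function $u$ converges to the bubble with center $\xi_0$ and scale $\la_0^{1/\nu}$, and $\dot u$ converges to its variation. By (K2) and dominated convergence,
\[
\ep_*^{-m}\int_Bu^{2^*}(y-\bar x_0)\cdot\nabla K\to-mM,\qquad \ep_*^{1-m}\int_Bu^{2^*}\partial_eK\to-e\cdot\nabla_\xi M,
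\]
together with the variations.

At distance at least $d/8$ from the centers, $|\dot U_j|\le C\omega_jU_j$, and so $|\dot u|\le CW_\omega$. There, at the scale $d$, $\hat u=d^su/(c_Nq_*)$ and its variation converge in $C^1_{loc}$ to $V=\sum\la_j|Y-t_je_2|^{-s}$ and $\dot V$. Lemma~\ref{l:poh} gives the limits of the fluxes through $\partial B$. Since $\ep_*^md^s/q_*^2=2\zeta/\kappa$, we obtain the limit of $\mathcal D_0$. The flux contributes only $O(\delta)$ to $\mathcal N_0$ and $\dot{\mathcal N}_0$.

On the half-hyperplane, \eqref{dom} holds with $\ell=d$. For the variation of $\hat u$ the corresponding bound is $C\sum\omega_j(\varrho+|j|)^{-s}\le C\varrho^{2-s}$. So the integrands of $\mathcal T_0$ and $\dot{\mathcal T}_0$ are at most $C\varrho^{1-2s}$. This is integrable in dimension $s+1$, because $s\ge3$. We conclude by \eqref{flux} and its differentiated form, which follows in the same way from the case of finitely many charges.
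\end{proof}

By rotation invariance, Lemma~\ref{l:lim} applies at every index.

\begin{proposition}\label{p:ex}
For each large $k$ there is a solution $u_k=u_P$ of \eqref{eq} with $\theta_j=jd$, $\la_j=\la=1+o(1)$ and $\xi_j=\xi=o(1)$. It satisfies \eqref{uk}.
\end{proposition}

\begin{proof}
For such configurations $\mathcal D_j,\mathcal N_j,\mathcal T_j$ do not depend on $j$. By Lemma~\ref{l:lim}, $(\mathcal D_0,\mathcal N_0)$ converges uniformly to the map
\[
(\la,\xi)\mapsto\Bigl(2\zeta\bigl(\la^2-M(\xi,\la^{1/\nu})/M_0\bigr),\ \nabla_\xi M(\xi,\la^{1/\nu})|_E\Bigr).
\]
We have $M(0,\la^{1/\nu})=M_0\la^{1+\gamma}$ and $\gamma<1$. With \eqref{M}, this shows that $(1,0)$ is a non-degenerate zero. Brouwer degree gives zeros of $(\mathcal D_0,\mathcal N_0)$ converging to it.
\end{proof}

\begin{proposition}\label{p:un}
Let $\gamma\ge0$ and $k\to\infty$. Suppose that $P$ and $P'$ solve \eqref{red}, and that both satisfy $\theta_{j+1}-\theta_j=(1+o(1))d$, $\la_j=1+o(1)$, $\xi_j=o(1)$ uniformly. Then $P'$ is a rotation of $P$ for large $k$.
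\end{proposition}

\begin{proof}
Suppose not. Let $\dot P$ be the multiple of $P'-P$ normalized by
\begin{equation}\label{norm}
\max_j\bigl(|\dot d_j|+|\dot\la_j|+|\dot\xi_j|\bigr)=1,\qquad \dot d_j=(\dot\theta_{j+1}-\dot\theta_j)/d .
\end{equation}
Average the derivatives over the segment from $P$ to $P'$. By \eqref{red}, the averages of $\dot{\mathcal D}_j$ and $\dot{\mathcal N}_j$ vanish. The average of $\dot{\mathcal T}_j$ is a number $\dot T_k$ independent of $j$.

Choose any index, relabel it as $0$, and rotate $P$ and $P'$ so that $\theta_0=\theta_0'=0$. This does not change $\dot T_k$, and it makes $\dot P$ admissible. By Lemma~\ref{l:lim}, $\dot T_k$ is bounded, so we may assume $\dot T_k\to\dot T$. Pass to the limit in the averaged equations at each fixed $j$. By \eqref{M}, the equation for $\mathcal N_j$ gives $\dot\xi_j\to0$. The other two show that the limits of $(\dot\la_j,\dot d_j)$ solve the linearized system of Lemma~\ref{l:lin}. As the base index was arbitrary,
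\[
\dot\xi_j\to0,\qquad \dot d_j\to c\,\dot T,\qquad \dot\la_j\to\frac{sc}{1-\gamma}\dot T\qquad\text{uniformly in }j .
\]
But $\sum_j\dot d_j=0$, because the gaps of both configurations add up to $2\pi$. So $\dot T=0$, which contradicts \eqref{norm}.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorems~\ref{th1} and~\ref{th2}]
If either theorem fails, there is a sequence of solutions $u=v_n$ with $\sup u/U\to\infty$, none of which is a rotation of any $u_k$.

In Theorem~\ref{th2}, condition \eqref{star} is vacuous. In Theorem~\ref{th1} it follows from (K3); in setting (II) recall that finite blow-up points are limits of bubbles, so they lie in $\{y''=0\}$. Condition \eqref{van} holds automatically if $\gamma>0$, and by hypothesis and elliptic estimates if $\gamma=0$. Thus Propositions~\ref{p:dec} and~\ref{p:reg} apply.

The matrix $(\int\chi\psi_l\psi_{l'})$ is invertible. By the implicit function theorem, applied to each bubble separately, we can change $x_j$ and $\ep_j$ by $o(\ep_j)$ so that $\int(u-U_j)Z_{j,l}=0$ for all $l$. In setting (II), local uniqueness keeps $x_j''=0$. We obtain a configuration $P$ with the asymptotics required in Proposition~\ref{p:un}, and still $u=(1+o(1))W$.

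By Lemma~\ref{l:red}, $u=u_P$. So $P$ solves \eqref{red}. By Propositions~\ref{p:ex} and~\ref{p:un}, $u$ is a rotation of $u_k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
Now $\frac4s-1\le\gamma<0$. Let $k$ be even, let $\theta_j=jd$, and let $(\la_j,\xi_j)$ have period $2$. The configuration is symmetric under reflection in the hyperplane containing $\Pi_{\theta_j}$, so $\mathcal T_j=\mathcal T_{j-1}$. It remains to solve $\mathcal D_i=0$, $\mathcal N_i=0$ for $i=0,1$. By Lemma~\ref{l:lim}, it suffices to find a domain on which the limit map has nonzero degree.

Put $a=2^{-s}$, $t=\la_1/\la_0$ and
\[
L_i=\log\bigl(a\la_i+(1-a)\la_{1-i}\bigr)-\gamma\log\la_i .
\]
By \eqref{M}, the zeros of the limit map have $\xi_0=\xi_1=0$. For $\xi_i=0$, the limit of $\mathcal D_i$ is $2\zeta\la_i\bigl(a\la_i+(1-a)\la_{1-i}-\la_i^\gamma\bigr)$, which has the sign of $L_i$. Deform $\mathcal N_i$ linearly to $\xi_i$, then the argument $\xi_i$ of $\mathcal D_i$ to $0$, and then $\mathcal D_i$ linearly to $L_i$. These homotopies do not change the zero set. We have
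\[
L_0=(1-\gamma)\log\la_0+\log\bigl(a+(1-a)t\bigr),\qquad L_1-L_0=F(t):=\log\frac{at+1-a}{a+(1-a)t}-\gamma\log t .
\]

Since $\gamma<0$, $F(t)\to-\infty$ as $t\to0$. Also $F(1)=0$ and $F'(1)=2^{1-s}-(1+\gamma)<0$. So there are $0<t_1<t_2<1$ with $F(t_1)<0<F(t_2)$. For large $\Lambda_0$, $L_0$ is negative at $\la_0=\Lambda_0^{-1}$ and positive at $\la_0=\Lambda_0$. Hence the degree on
\[
\{\Lambda_0^{-1}<\la_0<\Lambda_0,\ \ t_1<t<t_2,\ \ |\xi_0|<1,\ \ |\xi_1|<1\}
\]
is $\pm1$. Taking $\Lambda>\Lambda_0/t_1$, we obtain the required solutions, with $c_i=t_i^{1/\nu}$.

Away from $\Gamma$ they are $O(kq_*U)=o(U)$. They have two families of local maxima, whose heights are comparable but have a ratio bounded away from $1$. For the solutions \eqref{uk}, all local maxima of height comparable to the maximum have asymptotically the same height. So the two kinds of solutions are different.
\end{proof}

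\appendix

\section{An estimate for the Green's function}

Part (a) below is the classical $3G$ argument; see \cite{CFZ}.

\begin{lemma}\label{l:A}
The norm $\|V\|_\cK=\sup G*|V|$ is invariant under $V\mapsto t^2V(x+t\,\cdot)$, and it has the following properties.
\begin{itemize}
\item[(a)] If $F=G*f$ with $f\ge0$, then $G*(|V|F)\le2^{s+1}\|V\|_\cK F$.
\item[(b)] If $|V_n|\le C(1+|y|)^{-4}$ and $V_n\to0$ a.e., then $\|V_n\|_\cK\to0$.
\item[(c)] $\|\mathbf 1_{\{|z|\le t\}}\|_\cK\le Ct^2$ for all $t>0$.
\end{itemize}
\end{lemma}

\begin{proof}
One of $|y-w|$ and $|w-x|$ is at least $\frac12|y-x|$. Therefore
\[
G(y-w)G(w-x)\le2^sG(y-x)\bigl(G(y-w)+G(w-x)\bigr).
\]
Multiply by $|V(w)|f(x)$ and integrate to get (a).

In (b), $V_n\to0$ in $L^r$ for all $r\in(\frac N4,\infty)$. Split $G$ at $|y|=1$ and apply H\"older's inequality with one exponent above $\frac N2$ and one below.

For (c), the set $\{|z|\le t\}$ meets any ball of radius $\rho\ge t$ in volume at most $Ct^{N-1}\rho$. Summing over $\rho=2^it$, $i\ge0$, bounds the norm by $Ct^2+Ct^{N-1}\sum\rho^{1-s}\le Ct^2$.
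\end{proof}

\end{document}
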